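# Almost sure weak turbulence for the Calogero–Sutherland derivative NLS on $\mathbb T$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behavior of almost every solution of the focusing Calogero–Sutherland derivative NLS on the torus, for smooth Gaussian data in the Hardy space and with no restriction on the mass. Almost surely the solution is global, and it is either almost periodic in every Sobolev space or weakly turbulent. In the second case
$$\sup_{0\le t\le T}\|u(t)\|_{H^s}=T^{2s+o(1)}\quad\text{as } T\to\infty,\quad\text{for every } s>0,$$
and the time-averaged mass at frequencies above $N$ is comparable to $1/N$. Both cases have positive probability in every range of masses above the threshold $1$. Up to a null set, the turbulent data are exactly the limits of finite-time blow-up data. They are characterized by a positivity condition on the eigenvalues of the Lax operator.

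## 1. Introduction and main results

### 1.1. Setup and background

This paper concerns typical solutions of the *focusing Calogero–Sutherland derivative NLS*
$$\boxed{i\partial_tu=-\partial_x^2u-2D\Pi(|u|^2)\,u}\tag{CS}$$
on $\mathbb T=\mathbb R/2\pi\mathbb Z$. As usual, $D=-i\partial_x$, and $\Pi$ projects onto the Hardy space $L^2_+$ of functions without negative frequencies. We put $z=\mathrm e^{ix}$, $\langle f,h\rangle=\frac1{2\pi}\int f\bar h$ and $H^\infty_+=L^2_+\cap C^\infty(\mathbb T)$. The *mass* is $M=\|u\|_{L^2}^2$. With $T_vf=\Pi(vf)$, the Lax operator of (CS) is
$$L_u=D-T_uT_{\bar u}.$$
Its eigenvalues $\lambda_0\le\lambda_1\le\dots$ are conserved. The following is known.

- Badreddine [1] proved global well-posedness for $M<1$ and found an explicit formula for the solution, following Gérard's formula for the Benjamin–Ono equation [9].
- Chen and Lenzmann [6] constructed finite-time blow-up for every mass in $(1,\infty)\setminus\{2\}$ and classified blow-up for finite-gap data. Their examples are limits of finite-gap data with bounded orbits.
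- Gérard and Pushnitski [13] showed that, for general smooth data, the explicit formula loses mass only in integer units.

These results do not say what a typical solution of mass $M>1$ does. A priori it could blow up, stay bounded, or send mass to higher and higher frequencies.

*Comparison to other results on growth of Sobolev norms.* Bourgain [3] asked whether, and how fast, Sobolev norms can grow for Hamiltonian PDEs on tori. Large finite growth was obtained for the cubic NLS in [7]. Unbounded orbits were found on waveguides in [14] and, recently, on tori in [4, 5]. These works construct particular solutions. For the cubic Szegő equation, Gérard and Grellier [10] proved superpolynomial growth along a sequence of times for Baire generic data. For the real-line version of (CS), Gérard and Lenzmann [12] showed that multi-solitons grow like $|t|^{2s}$, and blow-up was constructed in [16]. We know of no earlier autonomous Hamiltonian PDE on a compact manifold for which an exact positive growth exponent has been established with positive probability.

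### 1.2. Random initial data

Let $\mu$ be the law on $H^\infty_+$ of
$$\boxed{u_0(z)=\sum_{n\ge0}\sigma_n\gamma_nz^n,}$$
where the $\gamma_n$ are independent standard complex Gaussians and $\sigma_n>0$. We assume that, for some concave function $\varphi:[0,\infty)\to[0,\infty)$,
$$\frac{\log(1/\sigma_n)}{\varphi(n)}\to1\quad\text{and}\quad\frac{\varphi(n)}{\log n}\to\infty.\tag{1.1}$$
Examples are analytic data, $\sigma_n=C\mathrm e^{-cn}$, Gevrey data, $\sigma_n=C\mathrm e^{-c\sqrt n}$, and $\sigma_n=C\mathrm e^{-\log^2(n+3)}$. The measure $\mu$ charges every nonempty open subset of $H^\infty_+$.

### 1.3. The almost sure dichotomy

Let $\mathcal B\subset H^\infty_+$ be the set of data that blow up at a finite positive time.

**Theorem 1.1** (Dichotomy and exact growth exponent). *There are disjoint open sets $\mathcal A,\mathcal T\subset H^\infty_+$, independent of $\mu$, with $\mu(\mathcal A\cup\mathcal T)=1$ and the following properties.*

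(i) **Almost periodicity:** *For every $u_0\in\mathcal A$, the solution is global and almost periodic with values in $H^\infty_+$.*

(ii) **Weak turbulence:** *For $\mu$-almost every $u_0\in\mathcal T$, the solution is global and*
$$\boxed{\lim_{T\to\infty}\frac{\log\sup_{0\le t\le T}\|u(t)\|_{H^s}}{\log T}=2s\quad\text{for every } s>0.}$$
*Moreover, $u(t_k)\to u_0$ in $H^\infty_+$ along some sequence $t_k\to\infty$.*

(iii) **Both regimes occur:** *For every nonempty open interval $I\subset(1,\infty)$, both $\mathcal A\cap\{M\in I\}$ and $\mathcal T\cap\{M\in I\}$ have positive measure.*

(iv) **Relation to blow-up:** *We have $\mu(\mathcal B)=0$, $\mathcal A\cap\overline{\mathcal B}=\emptyset$ and $\mathcal T\subset\overline{\mathcal B}$.*

The turbulent solutions also have universal statistics. We write $X\sim Y$ when $X/Y$ is bounded above and below by positive constants.

**Theorem 1.2** (Power-law spectrum and intermittency). *For $\mu$-almost every $u_0\in\mathcal T$ and all $N\ge1$, the following limit exists and satisfies*
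$$\boxed{\lim_{T\to\infty}\frac1T\int_0^T\sum_{n\ge N}|\widehat u(t,n)|^2\,dt\ \sim_{u_0}\ \frac1N.}$$
*For $s>0$ and $R\ge1$, the upper and lower densities of $\{t\ge0:\|u(t)\|_{H^s}>R\}$ are both $\sim_{s,u_0}R^{-1/s}$.*

*Remarks.* 1) By (iv), blow-up has probability zero, but its closure has nonempty interior. Almost every datum in this closure is turbulent, and almost every datum outside it is almost periodic.

2) The solution is smooth at each time, while its time-averaged spectrum has a power-law tail. The exponents do not depend on $\mu$ or on the mass.

3) We do not identify the $o(1)$ in the growth exponent, and (1.1) excludes Gaussian measures of finite regularity.

### 1.4. A spectral criterion

Let $\mathcal N(\lambda)=\#\{n:\lambda-1<\lambda_n<\lambda\}$.

**Theorem 1.3** (Criterion for turbulence). *For $\mu$-almost every $u_0$, we have $u_0\in\mathcal T$ if and only if there are numbers $p_n\ge0$ with $\sum p_n=1$ such that*
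$$\boxed{(-1)^{\mathcal N(\lambda)}\,\lambda\sum_{n\ge0}\frac{p_n}{(\lambda_n-\lambda)(\lambda_n+1-\lambda)}\le0}\tag{1.2}$$
*for all real $\lambda$ different from the points $\lambda_n$ and $\lambda_n+1$.*

### 1.5. Strategy of the proofs and main novelties

We rewrite the explicit formula as $u=g/\tau$, where $\tau$ and $g$ are smooth functions on an infinite-dimensional torus, evaluated along a linear flow. The Sobolev norms are then comparable to $\varrho^{-2s}$, where $\varrho$ measures how close the orbit is to a zero of $\tau$. For almost every datum, the zero set is either empty or behaves like a set of codimension two modulo translations. A line of length $T$ should pass within distance $1/T$ of such a set, which explains the exponent $2s$.

There are two difficulties. The first is that Sard's theorem fails on this torus. We replace it by showing that each high mode moves $g$ along a small circle, so that the zero set has curvature wherever it is degenerate. The second is that, at precision $1/T$, the orbit need not be equidistributed in the relevant angles. We construct vector fields that change exactly one angle or exactly one frequency, and we prove the hitting estimates along their flows. We then transfer the estimates to $\mu$ with a loss $T^{\varepsilon}$.

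Several ingredients come from earlier work. The matrix of the shift in the Lax eigenbasis was used by Gérard and Kappeler [11] and by Badreddine [1]. Quotients of determinants describe Matsuno's multiphase solutions [17]. The virial identity in Proposition 3.1(b) is due to Chen and Lenzmann [6]; see [13] for general data. Transporting Gaussian measures by truncated flows goes back to Cruzeiro [8]; see [19] for Hamiltonian PDEs. The use of shrinking targets is in the spirit of Sullivan's logarithm law [18].

## 2. Explicit formula and spectral data

Let $S$ be multiplication by $z$ on $L^2_+$. We use the following result of [1], in the form given in [6, Proposition 2.1].

**Proposition 2.1.** *Every $u_0\in H^\infty_+$ has a unique maximal solution $u\in C(I;H^\infty_+)$. Its $H^{1/2}$ norm tends to infinity at any finite endpoint of $I$, and*
$$u(t,z)=\big\langle(1-z\mathrm e^{-it(2L_{u_0}+1)}S^*)^{-1}u_0,1\big\rangle\qquad(t\in I,\ |z|<1).\tag{EF}$$

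Write $v\otimes w=\langle\cdot,w\rangle v$ and $L=L_u$. Since $T_v$ commutes with $S$ for $v\in H^\infty_+$, and $1-SS^*=1\otimes1$, we have
$$T_vT_{\bar w}-ST_vT_{\bar w}S^*=v\otimes w,\qquad \widetilde L:=L+u\otimes u=S(L+1)S^*.\tag{2.1}$$
Let $\mathcal S\subset H^\infty_+$ be the set of $u$ for which $L$ has simple spectrum. For $u\in\mathcal S$, let $f_n$ be normalized eigenfunctions, $P_n=f_n\otimes f_n$, and $\mathcal R_n=\sum_{m\ne n}(\lambda_m-\lambda_n)^{-1}P_m$. Set
$$a_n=\langle u,f_n\rangle,\quad b_n=\langle S^*u,f_n\rangle,\quad e_n=\langle1,f_n\rangle,\quad B_{mn}=\langle S^*f_n,f_m\rangle.$$
Then $b=Ba$, $BB^*=1$, $B^*B=1-e\otimes e$, and (2.1) gives
$$(\lambda_m+1-\lambda_n)B_{mn}=b_m\bar a_n.\tag{2.2}$$
Let $J$ be the backward shift on sequences and put $K=B-J$. We denote the rapidly decreasing sequences by $\mathfrak s$ and the $n$-th unit sequence by $\mathbf 1_n$.

We call a map on an open subset of $H^\infty_+$ *smooth* if its directional derivatives of all orders are jointly continuous, and are bounded when the base point and the directions range over bounded sets. Such a map is $C^\infty$ on every Banach space continuously embedded in $H^\infty_+$.

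**Lemma 2.2.** *The set $\mathcal S$ is open. Near each of its points, the phases of the $f_n$ can be chosen so that the following holds.*

(i) *The arrays $K,a,b,e$ are smooth functions of $u$ with rapidly decreasing values.*

(ii) *The $\lambda_n$ are real analytic, each of their derivatives is bounded uniformly in $n$, and $\lambda_n=n+O(1)$. The sequence $\lambda_{n-1}+1-\lambda_n$ is rapidly decreasing.*

(iii) *As $n\to\infty$, $b_{n-1}=(1+o(1))a_n$ and $e_n=O(|a_n|)$. If $\max(m,n)$ is large and $n\ne m+1$, then $|\lambda_m+1-\lambda_n|\ge\frac12$.*

*Proof.* **Step 1.** For any $u\in H^\infty_+$, min–max gives $n-\|u\|_\infty^2\le\lambda_n\le n$. By (2.1), the $n$-th eigenvalue of $\widetilde L\ge L$ is $\lambda_{n-1}+1$ for large $n$. So the numbers $\lambda_{n-1}+1-\lambda_n$ are eventually nonnegative. Their partial sums are bounded, so they tend to zero. The eigenvalues are locally Lipschitz in $u\in L^\infty$, uniformly in $n$. Hence the high eigenvalues are uniformly separated on a small $H^1$-ball around any $u$, and all of them are if $u\in\mathcal S$. This gives openness and the last claim in (iii). By contour integration, the $P_n$ and $\lambda_n$ are analytic on the ball, with derivatives bounded uniformly in $n$.

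**Step 2.** Since $\lambda_n^ka_n=\langle L^ku,f_n\rangle$, the sequence $a$ decreases rapidly, uniformly for $u$ in bounded sets. The same holds for $b$ and $e$, and by (2.2) for the entries $B_{mn}$ with $n\ne m+1$. The rows of $B$ are unit vectors, so $1-|B_{m,m+1}|$ decreases rapidly too. As $b_m=O(1/m)$ on the whole ball, $B_{m,m+1}\neq0$ there for $m\ge n_1$.

Start from eigenfunctions with uniformly bounded derivatives, and adjust their phases successively so that $B_{m,m+1}>0$ for $m\ge n_1$. Then $K$ is rapidly decreasing, and every derivative of $K,a,b,e$ grows at most polynomially in the indices. The Landau–Kolmogorov interpolation inequality on line segments shows that these derivatives decrease rapidly. This proves (i), and (2.2) with $n=m+1$ completes (ii).

Finally, $b=Ba$ and (2.2) give $b_{n-1}=B_{n-1,n}a_n+o(1)b_{n-1}$. The identity $L1=-\langle1,u\rangle u$ gives $\lambda_ne_n=-\langle1,u\rangle a_n$. ∎

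## 3. The tau function

### 3.1. Construction

Let $\mathbb T^\infty$ be the compact group of sequences of angles $\theta=(\theta_n)_{n\ge1}$, and set $\theta_0=0$. For $u\in\mathcal S$ put
$$\mathsf K_{mn}=\mathrm e^{i(\theta_{m+1}-\theta_n)}K_{mn},\quad\mathsf a_n=\mathrm e^{i\theta_n}a_n,\quad\mathsf e_n=\mathrm e^{i\theta_n}e_n,\quad A=J+\mathsf K.$$
Up to a diagonal unitary conjugation, $(A,\mathsf a,\mathsf e)$ is the triple $(\operatorname{diag}(\mathrm e^{i(\theta_{m+1}-\theta_m)})B,\,a,\,e)$. With $\Lambda=\operatorname{diag}(\lambda_n)$ we therefore have
$$A^*A=1-\mathsf e\otimes\mathsf e,\qquad A\Lambda-\Lambda A=A-A\mathsf a\otimes\mathsf a.\tag{3.1}$$
For $|z|\le1$, the inverse of $1-zJ$ on $\mathfrak s$ is given by $(G_zy)_m=\sum_{n\ge m}z^{n-m}y_n$. The matrix $Q_z=zG_z\mathsf K$ is rapidly decreasing, and $1-zA=(1-zJ)(1-Q_z)$. Define
$$\boxed{\tau_z=\det(1-Q_z),\qquad\xi_z=\tau_z(1-Q_z)^{-1}G_z\mathsf a,\qquad g_z=\langle\xi_z,\mathsf e\rangle.}$$
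By Fredholm's theory, these are smooth for $|z|\le1$, including at zeros of $\tau_z$, and $\xi_z\in\mathfrak s$. We omit the subscript when $z=1$ and regard $\tau,g$ as functions of $(\theta,u)$. Conjugation by $\operatorname{diag}(\mathrm e^{inx})$ shows that
$$(\tau_z,g_z)=(\tau,g)(\theta+x\mathbf n,u)\quad\text{for } z=\mathrm e^{ix},\quad\text{where }\mathbf n=(1,2,3,\dots).$$
Accordingly, $\partial_x$ will denote the derivative in the direction $\mathbf n$.

Fredholm's series reads
$$\det(1-G\mathsf K)=\sum_{k\ge0}\frac{(-1)^k}{k!}\sum\mathsf K_{m_1n_1}\cdots\mathsf K_{m_kn_k}\det(G_{n_im_j}),$$
and the last determinant is at most $k^{k/2}$ by Hadamard's inequality. Also $g=\det(1-G(\mathsf K-\mathsf a\otimes\mathsf e))-\tau$. Hence
$$(\tau,g)=\mathcal E(\Xi),\qquad\Xi=(\mathsf K,\mathsf a,\bar{\mathsf e}),\tag{3.2}$$
where $\mathcal E$ is entire on $\ell^1(\mathbb N^2)\times\ell^1\times\ell^1$ and bounded on bounded sets.

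Let $\mathfrak h$ be the space of real sequences with $\sum n^{-4}|h_n|<\infty$. By Lemma 2.2, $\tau$ and $g$ are smooth in $(\theta,u)\in\mathfrak h\times\mathcal S$, with bounds uniform in $\theta$. Nearby points of $\mathbb T^\infty$ have nearby lifts to $\mathfrak h$, so we may use calculus on $\mathbb T^\infty$. The *frequency vector* $\omega(u)\in\mathfrak h$, given by
$$\omega_n=\sum_{k<n}(2\lambda_k+1)=n^2+O(n),$$
is smooth in $u$ as well.

**Proposition 3.1.** (a) *For $|z|<1$, we have $\tau_z\neq0$ and*
$$\frac{g_z}{\tau_z}=\langle(1-zA)^{-1}\mathsf a,\mathsf e\rangle,\qquad-\frac{z\partial_z\tau_z}{\tau_z}=\langle zA(1-zA)^{-1}\mathsf a,\mathsf a\rangle.\tag{3.3}$$
*In particular, $\tau$ and $g$ do not depend on the phases of the $f_n$.*

(b) *We have $\tau=0$ if and only if $1$ is an eigenvalue of $A$ on $\ell^2$. The eigenspace is then spanned by a unit vector $\phi\in\mathfrak s$ with $A^*\phi=\phi$, $\langle\phi,\mathsf e\rangle=0$ and $\langle\phi,\mathsf a\rangle=1$. Moreover, $\partial_x\tau\ne0$ and $\xi=i(\partial_x\tau)\phi$.*

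(c) *Everywhere on $\mathbb T^\infty$,*
$$\boxed{|g|^2=M|\tau|^2-2\operatorname{Im}(\bar\tau\,\partial_x\tau).}\tag{3.4}$$

*Proof.* (a) Since $A$ is a contraction, only the second formula needs proof. Differentiating the determinant gives
$$-z\partial_z\tau_z/\tau_z=\sum_{k\ge1}z^k\operatorname{tr}(A^k-J^k)=\sum_{k\ge1}z^k\sum_n(A^k)_{nn}.$$
By (3.1), $[A^k,\Lambda]=kA^k-\sum_{j=1}^kA^j\mathsf a\otimes(A^*)^{k-j}\mathsf a$. The left side has zero diagonal, so $\sum_n(A^k)_{nn}=\langle A^k\mathsf a,\mathsf a\rangle$.

(b) As $1-J$ is injective on $\ell^2$, we have $\ker(1-A)=\ker(1-Q)\subset\mathfrak s$. If $A\phi=\phi$, then $A^*\phi=\phi$ because $A$ is a contraction. Testing (3.1) on $\phi$ gives $\langle\phi,\mathsf e\rangle=0$ and $|\langle\phi,\mathsf a\rangle|=\|\phi\|$. Hence the eigenspace is a line, and we can normalize $\phi$ as stated.

By the mean ergodic theorem, $(1-r)(1-rA)^{-1}\mathsf a\to\phi$ as $r\nearrow1$. Then (3.3) gives $|\tau_r|=(1-r)^{1+o(1)}$, so $\partial_z\tau_z\ne0$ at $z=1$. The formula for $\xi$ follows from $\xi_r=\tau_r(1-rA)^{-1}\mathsf a$.

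(c) With $y=(1-zA)^{-1}\mathsf a$, (3.3) gives
$$M-2\operatorname{Re}\frac{z\partial_z\tau_z}{\tau_z}=\|y\|^2-|z|^2\|Ay\|^2.$$
If $\tau\ne0$, the right side tends to $|g/\tau|^2$ as $z\to1$, by (3.1). The case $\tau=0$ follows by continuity, since these zeros are isolated in $x$. ∎

### 3.2. Sobolev norms

Define
$$Z(u)=\{\theta\in\mathbb T^\infty:\tau(\theta,u)=0\},\qquad\varrho(\theta,u)=\min_{x}\,(|\tau|+|g|)(\theta+x\mathbf n,u).$$
By (3.4), $\varrho=0$ exactly on $Z(u)+\mathbb R\mathbf n$. Where $\varrho>0$, the function $u_\theta(z)=g_z/\tau_z$ belongs to $H^\infty_+$ and depends continuously on $\theta$.

**Lemma 3.2.** *Fix $u\in\mathcal S\setminus\{0\}$. For $s>0$, uniformly on $\{\varrho>0\}$,*
$$\boxed{\|u_\theta\|_{H^s}\sim_{s,u}\varrho(\theta,u)^{-2s}.}$$

*Proof.* Let $d=\min_x|\tau(\theta+x\mathbf n)|$. By Proposition 3.1(b) and compactness, $|\partial_x\tau|\gtrsim1$ wherever $|\tau|$ is small. At a critical point of $x\mapsto|\tau|^2$, (3.4) reads $|g|^2=M|\tau|^2\pm2|\tau||\partial_x\tau|$. Thus $|g|^2\sim|\tau|$ there, if $|\tau|$ is small. This gives $\varrho^2\lesssim d$. Conversely, suppose that $|\tau|+|g|=\varrho$ is small at $x_0$. Then $|\tau|$ has a local minimum within $O(\varrho)$ of $x_0$, where $|g|\lesssim\varrho$. Hence $d\sim\varrho^2$.

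Dividing (3.4) by $|\tau|^2$ and integrating in $x$ gives $\|u_\theta\|_{L^2}^2=M$, because $\tau_z$ has no zeros in the closed disk. Differentiating $\tau u_\theta=g$ in $x$ gives $\|u_\theta\|_{H^k}\lesssim d^{-1}(1+\|u_\theta\|_{H^{k-1}})$. So $\|u_\theta\|_{H^s}\lesssim d^{-s}$ for integer $s$, and for all $s$ by interpolation.

At the minimum of $|\tau|$, we have $|u_\theta|^2\sim1/d$ if $d$ is small. Since $\|u_\theta\|_\infty^2\lesssim\|u_\theta\|_{L^2}\|u_\theta\|_{H^1}$, it follows that $\|u_\theta\|_{H^1}\gtrsim1/d$. Interpolation against the upper bounds gives the lower bound for every $s>0$. ∎

The operator $S^*$ has no unimodular eigenvalue, so $\varrho(0,u)>0$. Comparing (EF) with (3.3), and using Proposition 2.1 and Lemma 3.2, we obtain the following.

**Corollary 3.3.** *For $u_0\in\mathcal S$, the maximal interval $I$ is the component of $0$ in $\{t:\varrho(-t\omega(u_0),u_0)>0\}$. On this interval, $u(t)=(u_0)_{-t\omega(u_0)}$.*

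## 4. Geometry of the singular set

Fix $u\in\mathcal S$ and $\theta\in Z(u)$. Let $\tau_x^*$ be the value of $\partial_x\tau$ at this point, and set
$$F=\big(\operatorname{Re}(\tau/\tau_x^*),\,g\big)\in\mathbb R\times\mathbb C\cong\mathbb R^3.$$
Near $(\theta,u)$, the functions $F$ and $\tau$ have the same zeros. Indeed, if $g=0$ and $\tau=is\tau_x^*$ with $s$ real, then (3.4) becomes $s\big(Ms|\tau_x^*|^2+2\operatorname{Re}(\overline{\tau_x^*}\partial_x\tau)\big)=0$, which forces $s=0$. Differentiating (3.4) at a zero shows that $\mathrm d\tau$ takes values in $\mathbb R\,\partial_x\tau$. So $\mathrm dF$ and $\mathrm d(\tau,g)$ have the same kernel at nearby zeros.

We call $\theta$ *regular* if $\mathrm d_\theta F$ has rank three. The two sets in Theorem 1.1 are
$$\boxed{\mathcal A=\{u\in\mathcal S:Z(u)=\emptyset\},\qquad\mathcal T=\{u\in\mathcal S:Z(u)\text{ has a regular point}\}.}$$
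They are open, by compactness and by the implicit function theorem respectively.

### 4.1. Linearization

**Lemma 4.1.** *There is a bounded functional $\mathcal K(v)=\sum k_mv_m$ on $\ell^1$, with $|k_m|\to1$, such that $\mathcal K((1-A)y)=\langle y,\mathsf e\rangle$ for $y\in\mathfrak s$. For every rapidly decreasing variation $\dot\Xi$,*
$$\mathrm d\mathcal E(\dot\Xi)=i\tau_x^*\Big(-\langle\dot{\mathsf K}\phi,\phi\rangle,\ \mathcal K(\dot{\mathsf K}\phi)+\langle\phi,\dot{\mathsf e}\rangle\Big).\tag{4.1}$$

*Proof.* The operator $Q$ is compact on $\ell^\infty$, maps it into $\mathfrak s$, and has $\ker(1-Q)=\mathbb C\phi$. Since $1-A=(1-J)(1-Q)$, the Fredholm alternative shows that $(1-A)\mathfrak s=\mathfrak s\cap\phi^\perp$. It also shows that, for $v\in\mathfrak s$, the equation
$$(1-A)y=w:=v-\langle v,\phi\rangle\mathsf a$$
has a solution with $\|y\|_\infty\lesssim\|Gw\|_\infty\lesssim\|v\|_1$. Set $\mathcal K(v)=\langle y,\mathsf e\rangle$. This is well defined because $\phi\perp\mathsf e$.

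For $v=\mathbf 1_m$, the relation $y=Qy+Gw$ gives $y_m\to1$ as $m\to\infty$. Hence, by (3.1),
$$|k_m|^2=\|y\|^2-\|Ay\|^2=2\operatorname{Re}\langle y,w\rangle-\|w\|^2\to1.$$
The identity $(1-A)\xi=\tau\mathsf a$ holds for all rapidly decreasing $\Xi$. Differentiating it gives $(1-A)\dot\xi=i\tau_x^*\dot{\mathsf K}\phi+\dot\tau\mathsf a$. Pairing with $\phi$ yields $\dot\tau$, and $\dot g=\langle\dot\xi,\mathsf e\rangle+\langle\xi,\dot{\mathsf e}\rangle$ yields $\dot g$. ∎

### 4.2. The effect of high modes

Write $\partial_n=\partial/\partial\theta_n$.

**Lemma 4.2.** *There are $\zeta_n\in\mathbb C$ with $|\zeta_n|=(1+o(1))|\tau_x^*||a_n|/n$, and a nonnegative sequence $\epsilon\in\mathfrak s$ with $\epsilon_n=O(|a_n|)$ for large $n$, such that, as $n\to\infty$ and uniformly in $h\in\mathfrak h$,*
$$\partial_nF=(0,i\zeta_n)+o(|\zeta_n|),\tag{4.2}$$
$$\partial_h\partial_nF=-h_n\big[(0,\zeta_n)+o(|\zeta_n|)\big]+O\Big(|a_n|\sum_k\epsilon_k|h_k|\Big).\tag{4.3}$$

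*Proof.* Let $\Xi_n^+$ consist of the entries $\mathsf K_{n-1,k}$ with $k\ne n$, together with $\mathsf a_n$. Let $\Xi_n^-$ consist of the entries $\mathsf K_{m,n}$ with $m\ne n-1$, together with $\bar{\mathsf e}_n$. All other entries are zero. Then $\partial_n\Xi=i(\Xi_n^+-\Xi_n^-)$. Put
$$\epsilon_n=\|\Xi_n^+\|_1+\|\Xi_n^-\|_1+|b_{n-1}|.$$
By (2.2) and Lemma 2.2, $\epsilon$ has the stated properties, and
$$\|\partial_h\Xi\|_1\le\sum_k\epsilon_k|h_k|,\qquad\partial_h\Xi_n^\pm=\pm ih_n\Xi_n^\pm+O\Big(|a_n|\sum_k\epsilon_k|h_k|\Big).$$
For the variation $\Xi_n^+$,
$$\dot{\mathsf K}\phi=\mathrm e^{i\theta_n}b_{n-1}\sum_{k\ne n}\frac{\phi_k\bar{\mathsf a}_k}{\lambda_{n-1}+1-\lambda_k}\,\mathbf 1_{n-1}=\frac{\mathrm e^{i\theta_n}b_{n-1}}n(1+o(1))\,\mathbf 1_{n-1}.$$
So (4.1) gives $\mathrm d\mathcal E(\Xi_n^+)=(o(|\zeta_n|),\zeta_n)$, with $\zeta_n$ of the stated size. It also gives $\mathrm d\mathcal E(\Xi_n^-)=O(|a_n\phi_n|)=o(|\zeta_n|)$. Both formulas now follow from (3.2) and the chain rule. ∎

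**Lemma 4.3.** *Suppose that $a_n\ne0$ for infinitely many $n$.*

(i) *If $\theta$ is not regular, then $\mathrm d_\theta F$ has rank two. Choose linear coordinates $(F_1,F_2,F_3)$ with $\mathrm d_\theta F_3=0$. Then the Hessian of $F_3$ is definite on a plane of finitely supported vectors in $\ker\mathrm d_\theta F$.*

(ii) *If $\theta$ is regular, then $Z(u)$ contains a regular point at which $\partial_xF$ and $\partial_\omega F$ are linearly independent.*

*Proof.* We consider only large indices with $a_n\ne0$.

(i) Since $\partial_xF=(1,\partial_xg)$, formula (4.2) shows that the rank is at least two. We can take $F_3=\alpha\operatorname{Re}(\tau/\tau_x^*)+\operatorname{Re}(\bar\beta g)$ with $\alpha\in\mathbb R$ and $|\beta|=1$. From $\partial_nF_3=0$ we get $\operatorname{Im}(\bar\beta\zeta_n)=o(|\zeta_n|)$. As $na_n\to0$, (4.3) then gives
$$|\partial_n^2F_3|=(1+o(1))|\zeta_n|,\qquad\partial_m\partial_nF_3=O(|a_ma_n|)=o(|\zeta_m\zeta_n|^{1/2})\quad(m\ne n).$$
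Choose four large indices for which $\partial_n^2F_3$ has the same sign. The Hessian is definite on the span of these four directions, and this span meets $\ker\mathrm d_\theta F$ in dimension at least two.

(ii) Suppose that the cross product $\partial_\omega F\times\partial_xF$ vanishes at $\theta$. Fix three coordinate directions on which $\mathrm d_\theta F$ is invertible. By (4.2), we can correct $\mathbf 1_n$ by $O(|\zeta_n|)$ in these directions to obtain a vector $h$ tangent to a curve in $Z(u)$. By (4.3),
$$\partial_h\partial_\omega F=-n^2(0,\zeta_n)+o(n^2|\zeta_n|),\qquad\partial_h\partial_xF=O(n|\zeta_n|).$$
Hence $\partial_h(\partial_\omega F\times\partial_xF)\ne0$ for large $n$. Nearby points of the curve have the required property. ∎

We identify $\mathbb T^m$ with the first $m$ coordinates of $\mathbb T^\infty$.

**Proposition 4.4** (Small-ball estimate). *Let $u_*\in\mathcal S$ have infinitely many $a_n\neq0$. There are $m$, $C$ and a neighborhood $U$ of $u_*$ such that*
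$$\big|\{q\in\mathbb T^m:\varrho(\theta+q,u)\le\delta\}\big|\le C\delta^2\qquad(u\in U,\ \theta\in\mathbb T^\infty,\ \delta>0).$$

*Proof.* **Step 1.** Let $\theta_*\in Z(u_*)$. We find $r>0$ and vectors $h_1,\dots,h_k$, each finitely supported or equal to $\mathbf n$, such that
$$\Big|\Big\{s\in\mathbb R^k:|s|\le r,\ \big|F\big(\theta+\textstyle\sum s_ih_i,u\big)\big|\le\delta\Big\}\Big|\le C\delta^3\tag{4.4}$$
for all $(\theta,u)$ near $(\theta_*,u_*)$. At a regular point, this follows from the inverse function theorem with $k=3$.

Otherwise, take $h_1,h_2$ on which $\mathrm d(F_1,F_2)$ is invertible, and let $h_3,h_4$ span the plane of Lemma 4.3(i). Use $(F_1,F_2,s_3,s_4)$ as coordinates. Since $\mathrm d_\theta F_3=0$ at the base point, the Hessian of $F_3$ in $(s_3,s_4)$ is unchanged there. It therefore stays uniformly definite nearby, say positive. In polar coordinates $(\rho,\vartheta)$ around a minimum of $F_3$ on a small closed disk, we have $\partial_\rho F_3\gtrsim\rho$. So $\{|F_3|\le\delta\}$ has area $O(\delta)$, and (4.4) follows.

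**Step 2.** Cover the compact set $Z(u_*)$ by finitely many smaller neighborhoods of this kind. Outside them, $|\tau|\gtrsim1$ for $u$ near $u_*$. Take $m$ so large that all the finitely supported $h_i$ lie in $\mathbb R^m$. Averaging (4.4) over translations gives
$$\big|\{(x,q)\in\mathbb T\times\mathbb T^m:(|\tau|+|g|)(\theta+x\mathbf n+q,u)\le\delta\}\big|\le C\delta^3.$$
If $\varrho\le\delta\le1$, then $|\tau|+|g|\lesssim\delta$ on an $x$-interval of length $\delta$. The result follows. ∎

### 4.3. Varying the potential

**Lemma 4.5.** *For every $u\in\mathcal S$ and $\theta\in Z(u)$, the vector $\partial_xF$ and the range of $\mathrm d_uF$ span $\mathbb R^3$.*

*Proof.* Vary $u$ in the direction $v=\eta Sf_n$, with $\eta\in\{1,i\}$, and let $n\to\infty$. We identify functions with their coordinates in the basis $(f_k)$. Write $\dot f_k=Rf_k$, where $R$ is a skew-adjoint matrix. Then $\dot K=[B,R]$ and $\dot e=-Re$.

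The diagonal part $R^{\rm d}$ of $R$ has polynomial growth and contributes nothing to (4.1). Indeed, it adds $-(1-A)R^{\rm d}\phi$ to $\dot{\mathsf K}\phi$, and $\langle R^{\rm d}\phi,\mathsf e\rangle$ to $\langle\phi,\dot{\mathsf e}\rangle$. The off-diagonal part is
$$R^\circ f_k=\mathcal R_k(T_vT_{\bar u}+T_uT_{\bar v})f_k.$$
With $\psi=T_vT_{\bar u}f_k$, we can write
$$nR^\circ f_k-\psi=\mathcal R_k\big[(n+\lambda_k-L)\psi+nT_uT_{\bar v}f_k\big]-P_k\psi.$$
The eigenvalue equation shows that $\mathrm e^{-inx}v$ is bounded in $H^1$ and that $\|f_k\|_{H^1}\lesssim1+k$. So the bracket is $O(1+k)$ in $L^2$. It tends weakly to zero, because its pairing with a fixed $f_m$ consists of pairings of $f_n$ with fixed smooth functions, multiplied by $O(n)$. The operators $\mathcal R_k:\ell^2\to\ell^1$ are compact and uniformly bounded. By dominated convergence,
$$nR^\circ y-T_vT_{\bar u}y\to0\quad\text{in }\ell^1,\quad\text{for every } y\in\mathfrak s.$$
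Take $y_k=\mathrm e^{-i\theta_k}\phi_k$, so that $\langle y,u\rangle=1$. Since $B$ is bounded on $\ell^1$,
$$n[B,R^\circ]y=[S^*,T_vT_{\bar u}]y+o(1)=\langle y,u\rangle S^*v+o(1)=\eta\mathbf 1_n+o(1)\quad\text{in }\ell^1.$$
Also $n\langle R^\circ y,e\rangle\to0$, because $v$ vanishes at $z=0$. Now (4.1) gives
$$n\,\mathrm d_uF(v)=\big(0,\ i\tau_x^*\,\eta\,\mathrm e^{i\theta_{n+1}}k_n\big)+o(1).$$
As $|k_n|\to1$ and $\partial_xF=(1,\partial_xg)$, the claim follows. ∎

Let $\mathcal V$ be the countable dense set of polynomials with coefficients in $\mathbb Q+i\mathbb Q$.

**Proposition 4.6.** *Let $u\in\mathcal S\setminus(\mathcal A\cup\mathcal T)$. Then $u\in\overline{\mathcal T}$. If $a_n\ne0$ for infinitely many $n$, there is $v\in\mathcal V$ such that $u+sv\in\mathcal T$ for all small $s>0$.*

*Proof.* Take $\theta\in Z(u)$, and suppose first that infinitely many $a_n$ are nonzero. Lemma 4.3(i) gives $h\in\ker\mathrm d_\theta F$ with $\beta=\frac12\partial_h^2F_3\ne0$. Lemma 4.5 gives $v\in\mathcal V$ such that $\alpha=\mathrm d_uF_3(v)$ satisfies $\alpha\beta<0$. Starting from $(\theta+qh,u+sv)$, solve $F_1=F_2=0$ by moving in two further fixed directions of $\mathfrak h$. The remaining equation is
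$$\alpha s+\beta q^2+O(s^2+|sq|+|q|^3)=0.$$
For small $s>0$ it has a simple root $q$, which gives a regular point of $Z(u+sv)$.

In general, Lemma 4.5 provides polynomials $v_1,v_2$ such that $\partial_xF$, $\mathrm d_uF(v_1)$, $\mathrm d_uF(v_2)$ form a basis. Adding to $u$ a small multiple of a non-rational function, and correcting by $v_1,v_2$, we find non-rational $u'$ arbitrarily near $u$ with $Z(u')\ne\emptyset$. Such a $u'$ has infinitely many $a_n\ne0$. Otherwise, by (2.2) and Lemma 2.2(iii), it would lie in a finite-dimensional $S^*$-invariant space $\operatorname{span}(f_0,\dots,f_N)$, and so be rational. By the first part, $u'\in\overline{\mathcal T}$. ∎

## 5. Spectral deformations and Gaussian measures

For $0<\nu<1$, let $X_\nu\subset H^\infty_+$ be the Banach space with norm
$$\|u\|_\nu=\sum_n\mathrm e^{\nu\varphi(n)}|\widehat u(n)|.$$
By (1.1), $\mu(X_\nu)=1$. Since $\varphi$ is increasing and subadditive, $T_v$ and $T_{\bar v}$ have norm at most $\|v\|_\nu$ on $X_\nu$. Let
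$$\mathcal G=\{u\in\mathcal S:a_nb_n\ne0\text{ for all }n\}.$$
For $u\in\mathcal G$, (2.2) shows that no $\lambda_n+1$ is an eigenvalue of $L$.

### 5.1. Moving one angle or one frequency

**Lemma 5.1.** *For each $j\ge1$, there are vector fields $Y_j$ and $Y_j'$ on an open set containing $\mathcal G$, real analytic on its intersection with each $X_\nu$, such that*
$$\mathrm d\omega(Y_j)=0,\qquad\mathrm d\omega(Y_j')=\mathbf 1_j.$$
*Moreover, the flow $\Phi_j^\beta$ of $Y_j$ satisfies*
$$(\tau,g)(\theta,\Phi_j^\beta u)=(\tau,g)(\theta+\beta\mathbf 1_j,u).\tag{5.1}$$

*Proof.* **Step 1.** Let $H$ be a finite real combination of the $P_n$. Let $W=\sum v_i\otimes w_i$ be a skew-adjoint operator of finite rank with $v_i,w_i\in H^\infty_+$. Suppose that
$$SHS^*-H+[W,\widetilde L]=w\otimes u+u\otimes w\quad\text{for some } w\in H^\infty_+.\tag{5.2}$$
Put $\Omega=\sum T_{v_i}T_{\bar w_i}$ and $Y=w-\Omega u$. We claim that
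$$\mathrm dL(Y)=H-[\Omega,L].\tag{5.3}$$
The map $\Gamma(X)=X-SXS^*$ is injective on matrices in the monomial basis. By (2.1), $\Gamma(\Omega)=W$, so $\Omega$ is skew-adjoint. Also by (2.1), $\Gamma(\mathrm dL(Y))=-Y\otimes u-u\otimes Y$ and $S[\Omega,L]S^*=[\Omega-W,\widetilde L]$. Hence
$$\Gamma([\Omega,L])=[W,\widetilde L]-\Omega u\otimes u-u\otimes\Omega u.$$
By (5.2), the two sides of (5.3) have the same image under $\Gamma$. This proves the claim. In particular, $\mathrm d\lambda_n(Y)=\langle Hf_n,f_n\rangle$.

**Step 2.** For $Y_j$, take $H=0$, $w=0$ and $W=-iS(P_{j-1}-P_j)S^*$, which commutes with $\widetilde L$. Along the flow, the eigenvalues are constant, and the eigenfunctions can be transported by $\dot f_n=-\Omega f_n$. We have $\Omega1=0$ and $S^*\Omega-\Omega S^*=S^*W$. So in this frame
$$\dot a=0,\qquad\dot e=0,\qquad\dot B=i(P_{j-1}-P_j)B.$$
By (3.3), this is (5.1).

**Step 3.** Next take $H=P_k$. Write $f=f_k$, $\tilde f=Sf$, $\lambda=\lambda_k$, and
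$$v_1=\frac{\mathcal R_ku}{2a_k},\qquad v_2=\tfrac12(L-\lambda-1)^{-1}\tilde f.$$
Modulo $\mathbb Cu$, we have
$$(\widetilde L-\lambda)f\equiv0,\quad(\widetilde L-\lambda-1)\tilde f\equiv0,\quad(\widetilde L-\lambda)v_1\equiv-\tfrac12f,\quad(\widetilde L-\lambda-1)v_2\equiv\tfrac12\tilde f.$$
Therefore $W=v_1\otimes f-f\otimes v_1+v_2\otimes\tilde f-\tilde f\otimes v_2$ satisfies (5.2), with $w$ a linear combination of $v_1,f,\tilde f$. The resulting field does not depend on the phase of $f$, and it moves only $\lambda_k$, at unit speed. We define $Y_j'$ as half the difference of the fields for $k=j-1$ and $k=j$.

**Step 4.** On $X_\nu$, the operator $D$ has compact resolvent and $L-D$ is bounded. By the Fredholm alternative, $(L-\lambda)^{-1}$ is bounded on $X_\nu$ for $\lambda\notin\sigma(L)$, and it is real analytic in $u\in X_\nu$. By contour integration, so are $P_k$ and $\mathcal R_k$. The formulas above now show that both fields are real analytic on $X_\nu$. ∎

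### 5.2. Typical potentials

We call $u\in\mathcal S$ *nonresonant* if the numbers $\pi,\omega_1,\omega_2,\dots$ are rationally independent.

**Proposition 5.2.** *For $\mu$-almost every $u$, we have $u\in\mathcal G\cap(\mathcal A\cup\mathcal T)$, and $u$ is nonresonant.*

*Proof.* We use the following observation. Let $C\subset H^\infty_+$ be closed, and consider the points $u\in C$ for which some $v\in\mathcal V$ satisfies $u+sv\notin C$ for all small $s>0$. These points form a $\mu$-null set. Indeed, for fixed $v$ they form a Borel set that meets each line parallel to $v$ in a countable set, and the conditional measures of $\mu$ on such lines are nondegenerate Gaussians.

Along any real line in $H^\infty_+$, the eigenvalues and eigenfunctions of $L$ can be arranged in analytic branches, by Rellich's theorem [15, Chapter VII, Theorem 3.9]. Consider the line $\mathbb Ru$, where all Fourier coefficients of $u$ are nonzero. At the origin, the branches are $n$ and $z^n$. So the eigenvalue branches are distinct, and the pairings of the eigenfunctions with $u$ and $S^*u$ do not vanish identically. All but countably many points of this line thus lie in $\mathcal G$. Hence $\mathcal G$ is dense.

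If $u\notin\mathcal S$, choose $v\in\mathcal V$ with $u+v\in\mathcal S$. The eigenvalue branches along $u+\mathbb Rv$ are distinct. Only finitely many of them can meet near $u$, by Step 1 of Lemma 2.2. The observation gives $\mu(\mathcal S)=1$.

The same observation shows that a real analytic function on $\mathcal S$ has a null zero set, unless it vanishes on a nonempty open set. This applies to $|a_nb_n|^2$, since $\mathcal G$ is dense. By Lemma 5.1, it also applies to $k\cdot\omega-\pi l$, for $l\in\mathbb Z$ and finitely supported integer vectors $k\ne0$. Finally, Proposition 4.6 and the observation with $C=H^\infty_+\setminus\mathcal T$ show that $\mathcal G\setminus(\mathcal A\cup\mathcal T)$ is null. ∎

### 5.3. A transference principle

We do not need to know whether the flows of Lemma 5.1 preserve the null sets of $\mu$. The following quantitative substitute is enough.

**Lemma 5.3.** *Let $V_1,\dots,V_m$ be Lipschitz vector fields on a neighborhood of an open ball $U\subset X_{1/2}$, each real analytic on $U\cap X_\nu$ for all $\nu\in(\frac12,1)$. Let $\Phi_q$, for $q\in[-r,r]^m$, be the composition of their flows for the times $q_1,\dots,q_m$. Let $E_T\subset U$, for $T\in2^{\mathbb N}$, be Borel sets. Suppose that, for some $\kappa>0$, all large $T$ and all $u\in U$,*
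$$\big|\{q:\operatorname{dist}_{X_{1/2}}(\Phi_qu,E_T)\le T^{-10}\}\big|\le CT^{-\kappa}.\tag{5.4}$$
*Then $\mu$-almost every $u$ belongs to only finitely many $E_T$.*

*Proof.* Put $\varepsilon=\kappa/2m$, and fix $\nu\in(0.8,1)$ with $80(1-\nu)<\varepsilon$. By separability, it suffices to work in a ball $\mathbb B\subset X_\nu$ such that $3\mathbb B\subset U$, and such that the $V_i$ and their differentials are bounded in $X_\nu$ on $3\mathbb B$.

Let $N$ be the least integer with $\varphi(N)>40\log T$. By (1.1), $N=T^{o(1)}$. Let $\mathsf P$ be the projection onto frequencies below $N$, and define $\widetilde\Phi_q$ using the fields $\mathsf PV_i$. On $3\mathbb B$,
$$\|V_i-\mathsf PV_i\|_{1/2}\lesssim\mathrm e^{-(\nu-1/2)\varphi(N)}\le T^{-12}.$$
By Gronwall's inequality, $\|\widetilde\Phi_qu-\Phi_qu\|_{1/2}\le T^{-10}$ for $u\in2\mathbb B$, $|q|_\infty\le T^{-\varepsilon}$ and large $T$.

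With the high frequencies frozen, $\mathsf PV_i$ is a vector field on $\mathbb C^N$. Its divergence with respect to the Gaussian measure is
$$\operatorname{tr}_{\mathbb R}(\mathsf P\,\mathrm dV_i\,\mathsf P)-2\operatorname{Re}\sum_{n<N}\sigma_n^{-2}\,\overline{\widehat u(n)}\,\widehat V_i(n).$$
On $3\mathbb B$, this is bounded by
$$CN+C\max_{n<N}\sigma_n^{-2}\mathrm e^{-2\nu\varphi(n)}\le T^{80(1-\nu)+o(1)}\le T^\varepsilon.$$
Liouville's formula therefore gives, for $|q|_\infty\le T^{-\varepsilon}$,
$$\mu(E_T\cap\mathbb B)\le\mathrm e^m\,\mu\{u\in2\mathbb B:\widetilde\Phi_qu\in E_T\}.$$
Averaging over these $q$ and using (5.4), we get $\mu(E_T\cap\mathbb B)\lesssim T^{m\varepsilon-\kappa}=T^{-\kappa/2}$. The Borel–Cantelli lemma concludes the proof. ∎

## 6. Almost sure growth of Sobolev norms

In this section $T$ is dyadic and $0<\kappa<1$. On small balls of $X_{1/2}$, the frequency vector $\omega$ is Lipschitz, and $\varrho$ is Lipschitz in $(\theta,u)\in\mathfrak h\times X_{1/2}$. By separability, it suffices to prove almost sure statements on a small ball $U\subset X_{1/2}$ around each relevant point $u_*\in\mathcal G\cap X_{1/2}$.

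### 6.1. The upper bound

**Proposition 6.1.** *For $\mu$-almost every $u$ and all large $T$,*
$$\min_{|t|\le T}\varrho(-t\omega(u),u)>T^{-1-\kappa}.$$

*Proof.* Take $m$ and $U$ from Proposition 4.4, and let $\delta=T^{-1-\kappa}$. Let $E_T$ be the set of $u\in U$ for which the inequality fails. We apply Lemma 5.3 to $Y_1,\dots,Y_m$.

Suppose that $\Phi_qu$ is within $T^{-10}$ of $E_T$. By Lemma 5.1 and the Lipschitz bounds, $\varrho(q-t\omega(u),u)\lesssim\delta$ for all $t$ in a subinterval of $[-2T,2T]$ of length $\delta$. By Proposition 4.4 and Fubini's theorem, the set of such $q$ has measure at most $C\delta^{-1}T\delta^2=CT^{-\kappa}$. This is (5.4). ∎

### 6.2. The lower bound

**Proposition 6.2.** *For $\mu$-almost every $u\in\mathcal T$, we have $u\in\overline{\mathcal B}$ and, for all large $T$,*
$$\min_{0\le t\le T}\varrho(-t\omega(u),u)\lesssim T^{-1+\kappa}.$$

*Proof.* **Step 1: the target as a graph.** Let $u_*\in\mathcal T\cap\mathcal G\cap X_{1/2}$. By Lemma 4.3(ii), there are $\theta_*\in Z(u_*)$ and $j\ge1$ such that $\partial_xF$, $\partial_\omega F$, $\partial_jF$ form a basis of $\mathbb R^3$ at $\theta_*$. Write $\theta'=(\theta_n)_{n\ne j}$.

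The implicit function theorem gives a function $\Psi(\theta',u)$, with bounded first and second derivatives near $(\theta_*',u_*)$, such that
$$\theta_j=\Psi(\theta',u)\quad\Longrightarrow\quad\theta+x\mathbf n-t\omega(u)\in Z(u)\ \text{ for some } x\text{ and some }|t|<1.\tag{6.1}$$
It is defined for $u$ near $u_*$ and for $\theta'$ in a box
$$\mathcal Q_\eta=\{\theta':|\theta_n-\theta_{*,n}|<\eta\text{ for all } n\le n_2,\ n\ne j\},$$
where we take lifts with $|\theta_n-\theta_{*,n}|\le\pi$ for all $n$.

Fix $u\in U$. Call an integer $k\geq1$ *good* if $-k\omega'(u)\in\mathcal Q_\eta$. For $|\alpha|,|\beta|\le r$, with $r$ small, let $u_{\alpha,\beta}$ be obtained from $u$ by following $Y_j'$ for time $\alpha$ and then $Y_j$ for time $\beta$. Then
$$\omega(u_{\alpha,\beta})=\omega(u)+\alpha\mathbf 1_j,$$
so the good integers do not depend on $(\alpha,\beta)$. For good $k$, put
$$\Theta_k(\alpha)=k(\omega_j(u)+\alpha)+\Psi(-k\omega'(u),u_{\alpha,0}).$$
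Uniformly in $k$, we have $\partial_\alpha\Theta_k=k+O(1)$ and $\partial_\alpha^2\Theta_k=O(1)$. By (5.1) and (6.1),
$$\min_{|t-k|\le1}\varrho(-t\omega(u_{\alpha,\beta}),u_{\alpha,\beta})\le C_0\operatorname{dist}(\beta-\Theta_k(\alpha),2\pi\mathbb Z).\tag{6.2}$$

**Step 2: a second moment.** Let $\delta=T^{-1+\kappa}$. Let $\chi$ be the indicator function of $[-\delta,\delta]\subset\mathbb T$ minus its mean $\delta/\pi$, and set
$$\mathcal X(\alpha,\beta)=\sum_{k<T,\ k\text{ good}}\chi(\beta-\Theta_k(\alpha)).$$
The convolution $\chi*\chi$ is $O(\delta)$ and has a periodic primitive of size $O(\delta^2)$. If $|k-l|$ exceeds a fixed constant, integration by parts gives
$$\int_{-r}^r(\chi*\chi)(\Theta_k-\Theta_l)\,d\alpha=O\Big(\frac{\delta^2}{|k-l|}\Big).$$
Consequently,
$$\int_{-r}^r\int_{\mathbb T}\mathcal X^2\,d\beta\,d\alpha\lesssim T\delta+\delta^2T\log T\lesssim T\delta.$$
Suppose that there are at least $c_0T$ good integers below $T$. If $\beta$ is at distance more than $\delta$ from all the corresponding $\Theta_k(\alpha)$, then $|\mathcal X|\ge c_0T\delta/\pi$. By Chebyshev's inequality, such pairs $(\alpha,\beta)$ form a set of measure $O(T^{-\kappa})$.

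**Step 3: transference.** Let $c_0$ be half the Haar measure of $\mathcal Q_{\eta/2}$. Define $E_T$ as the set of $u\in U$ with the following two properties:

- at least $c_0T$ positive integers $k<T$ satisfy $-k\omega'(u)\in\mathcal Q_{\eta/2}$;
- $\varrho(-t\omega(u),u)>(C_0+1)\delta$ for all $t\in[0,T]$.

Suppose that $u_{\alpha,\beta}$ is within $T^{-10}$ of $E_T$. Then $u$ has at least $c_0T$ good integers below $T$. By (6.2), $\beta$ is at distance more than $\delta$ from each corresponding $\Theta_k(\alpha)$. So Step 2 proves (5.4), and almost every $u\in U$ lies in only finitely many $E_T$.

For nonresonant $u$, the first property holds for all large $T$, by Weyl's equidistribution theorem. Hence the second must fail for all large $T$. This is the claimed bound.

**Step 4: nearby blow-up.** A nonresonant $u\in U$ has arbitrarily large good integers $k$. For each of them there is $\alpha=O(1/k)$ with $\Theta_k(\alpha)\in2\pi\mathbb Z$. By (6.2) and Corollary 3.3, $u_{\alpha,0}\in\mathcal B$. Thus $u\in\overline{\mathcal B}$. ∎

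### 6.3. Proof of Theorem 1.1

Proposition 5.2 gives $\mu(\mathcal A\cup\mathcal T)=1$. For $u_0\in\mathcal A$, the map $\theta\mapsto(u_0)_\theta$ is continuous from $\mathbb T^\infty$ to $H^\infty_+$. So Corollary 3.3 proves (i).

Proposition 6.1 and Corollary 3.3 give almost sure global existence. Applying Propositions 6.1 and 6.2 along a sequence $\kappa\to0$, we find that almost every $u_0\in\mathcal T$ satisfies
$$\min_{0\le t\le T}\varrho(-t\omega,u_0)=T^{-1+o(1)}.$$
By monotonicity, this extends from dyadic to all $T$. Lemma 3.2 now gives the growth law in (ii). Recurrence holds because $-t_k\omega\to0$ in $\mathbb T^\infty$ along some sequence $t_k\to\infty$, and $\varrho(0,u_0)>0$.

For (iv), we have just seen that $\mu(\mathcal B)=0$. The open set $\mathcal A$ is disjoint from $\mathcal B$, hence from $\overline{\mathcal B}$. By Proposition 6.2, the open set $\mathcal T\setminus\overline{\mathcal B}$ is null, hence empty.

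For (iii), it suffices to show that the two sets are nonempty, since they are open. Every constant function lies in $\mathcal A$, because then $K=0$ and $\tau=1$. For $\mathcal T$, consider
$$v(z)=\sqrt{\frac{1-p^2}{1+p^2}}\ \frac{z-p}{1-pz}\Big(1-\frac2{1-pz}\Big),\qquad v^{(k)}(z)=\sqrt k\,v(z^k),$$
with $0<p<1$ and $k\ge1$. By [6, Theorems 1.2 and 1.3], $v^{(k)}$ belongs to $\mathcal B$ and has mass $k(1+3p^2)/(1+p^2)$.

By [6, Section 3.1 and Proposition 5.1], the spectrum of $L_v$ consists of $p/(1-p)$, $-p/(1+p)$ and a ladder $\lambda_*+\mathbb Z_{\ge0}$. Here $\lambda_*$ has the eigenfunction $\psi=\big(\frac{z-p}{1-pz}\big)^2$. Since $\bar v\psi\in L^2_+$,
$$\lambda_*=\langle L_v\psi,\psi\rangle=2-\|v\|_{L^2}^2=\frac{1-p^2}{1+p^2}.$$
On functions of the form $z^jh(z^k)$, with $0\le j<k$, the operator $L_{v^{(k)}}$ acts on $h$ as $j+kL_v$. Its spectrum is therefore simple when $p$ is transcendental. For such $p$, Corollary 3.3 and Proposition 4.6 give $v^{(k)}\in\overline{\mathcal T}$. The corresponding masses are dense in $(1,\infty)$, which proves (iii). ∎

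### 6.4. Proof of Theorem 1.2

Let $u_0\in\mathcal T\cap\mathcal G$ be nonresonant, with a global solution, and let $\mathbb P$ be the Haar probability measure on $\mathbb T^\infty$. We claim that
$$\mathbb P\{\varrho\le\delta\}\sim\delta^2\qquad(0<\delta\le1).\tag{6.3}$$
The upper bound follows from Proposition 4.4. At a regular point, choose $i,j$ so that $\partial_xF$, $\partial_iF$, $\partial_jF$ form a basis. For all values of the other angles in a box of positive measure, $\varrho$ vanishes at some $(\theta_i,\theta_j)$. Since $\varrho$ is Lipschitz, the lower bound follows.

The orbit $-t\omega$ is equidistributed in $\mathbb T^\infty$. So the assertion about densities follows from (6.3) and Lemma 3.2.

Write $u=u_0$. The function $M_N(\theta)=\sum_{n\ge N}|\widehat{u_\theta}(n)|^2$ is bounded, and it is continuous outside the closed null set $\{\varrho=0\}$. Its time averages therefore converge to $\int M_N\,d\mathbb P$. By Lemma 3.2, $M_N\lesssim\min(1,N^{-2}\varrho^{-4})$, and (6.3) bounds the integral by $C/N$. On the other hand,
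$$\varrho^{-4}\lesssim\|u_\theta\|_{H^1}^2\lesssim N^2+M_N^{1/2}\|u_\theta\|_{H^2}\lesssim N^2+M_N^{1/2}\varrho^{-4}.$$
Hence $M_N\gtrsim1$ on $\{\varrho\le cN^{-1/2}\}$, for a small constant $c>0$. By (6.3), the integral is $\gtrsim1/N$. ∎

## 7. Proof of the spectral criterion

By Proposition 5.2, it suffices to show that, for $u\in\mathcal G$, the set $Z(u)$ is nonempty if and only if (1.2) can be satisfied.

**Step 1.** By Proposition 3.1(b), $Z(u)\neq\emptyset$ exactly when some unit vector $f\in L^2_+$ satisfies
$$|\langle S^*f,f_n\rangle|=|\langle f,f_n\rangle|\quad\text{for all } n.\tag{7.1}$$
Put $p_n=|\langle f,f_n\rangle|^2$ and
$$\Delta(\lambda)=1+\sum_n\frac{|a_n|^2}{\lambda_n-\lambda},\qquad H_p(\lambda)=\sum_n\frac{p_n}{(\lambda_n-\lambda)(\lambda_n+1-\lambda)}.$$
As $u$ is cyclic for $L$, the zeros of $\Delta$ are simple and are the eigenvalues $0$ and $\lambda_n+1$ of $\widetilde L$. So $\Delta(\lambda)$ has the sign of $-(-1)^{\mathcal N(\lambda)}\lambda$, and (1.2) says that $\Delta H_p\ge0$ on $\mathbb R$.

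For real $\lambda$, the resolvent identity for a rank-one perturbation gives
$$\langle(L-\lambda)^{-1}f,f\rangle-\langle(\widetilde L-\lambda)^{-1}f,f\rangle=\frac{|\langle(L-\lambda)^{-1}f,u\rangle|^2}{\Delta(\lambda)}.$$
The eigenfunctions of $\widetilde L$ are $1$ and $Sf_n$. Comparing residues, we see that (7.1) holds if and only if the left side equals $H_p$, that is,
$$\Delta(\lambda)H_p(\lambda)=\Big|\sum_n\frac{\langle f,f_n\rangle\bar a_n}{\lambda_n-\lambda}\Big|^2.\tag{7.2}$$
This proves that (1.2) is necessary.

**Step 2.** Conversely, suppose that $\Delta H_p\ge0$ for some probability vector $p$. The only possible poles of $\Delta H_p$ are the $\lambda_n$, and the coefficient of $(\lambda_n-\lambda)^{-2}$ is $|a_n|^2p_n$.

By Lemma 2.2, $\lambda_n-n+c$ decreases rapidly for some $c\in\mathbb R$. Extend $(\lambda_n)$ to a strictly increasing sequence indexed by $\mathbb Z$, with $\lambda_n=n-c$ for all sufficiently negative $n$. The entire function
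$$P(\lambda)=\sin\big(\pi(\lambda+c)\big)\prod_{n\in\mathbb Z}\frac{\lambda-\lambda_n}{\lambda-n+c}$$
has simple zeros at the $\lambda_n$, and $|P|\sim\mathrm e^{\pi|\operatorname{Im}\lambda|}$ away from them. Hence $P^2\Delta H_p$ is entire, of exponential type at most $2\pi$, and nonnegative on $\mathbb R$. It is integrable on the line $\operatorname{Im}\lambda=1$, and therefore on $\mathbb R$.

By the Fejér–Riesz–Akhiezer theorem [2, Section 7.5], every entire function with these properties equals $|E|^2$ on $\mathbb R$, for some entire $E\in L^2(\mathbb R)$ of exponential type at most $\pi$. The quotient $E/P$ tends to zero on large circles that stay away from the $\lambda_n$. Cauchy's formula gives
$$\frac{E(\lambda)}{P(\lambda)}=\sum_n\frac{c_n}{\lambda_n-\lambda}.$$
Comparing double poles, we find $c_n=0$ for $n<0$ and $|c_n|^2=|a_n|^2p_n$ for $n\ge0$. Thus $f=\sum_{n\ge0}(c_n/\bar a_n)f_n$ is a unit vector with $|\langle f,f_n\rangle|^2=p_n$ that satisfies (7.2). Hence $Z(u)\ne\emptyset$, and Theorem 1.3 is proved. ∎
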